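\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Pf}{{\sc Proof}. }
\newcommand{\EPf}{\hbox{}\hfill$\Box$\vspace{.5cm}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}
\title{Ends of complex hyperbolic surfaces and\\
three-manifold groups in $PU(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the fundamental group of a closed real hyperbolic
three-manifold has no discrete and faithful representation into $PU(2,1)$.
This follows from a more general theorem. A complex hyperbolic surface with
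finitely presented fundamental group and finitely many cusps of finite volume
has at most one other end, and that end carries the whole fundamental group.
\end{abstract}

\section{Introduction}

Real hyperbolic three-manifolds occur naturally in complex hyperbolic geometry.
There are closed ones which carry a spherical CR structure with discrete
holonomy in $PU(2,1)$ (see \cite{Sc}), but in those examples the holonomy has a
large kernel. It has been an open question whether the fundamental group of a
closed real hyperbolic three-manifold can be isomorphic to a discrete subgroup
of $PU(2,1)$ (see the survey \cite{K2} for this circle of problems).

In this paper we show that it cannot. More generally, a finitely presented
torsion-free discrete subgroup of $PU(2,1)$ has homological dimension at most
two, unless it is cocompact or contains a lattice of the Heisenberg group
(Theorem \ref{thm:dim}). Both statements come from Theorem \ref{thm:ends}, which
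describes the ends of the quotient of the ball. We assume neither geometrical
finiteness nor a bound on the injectivity radius or on the critical exponent.

For convex cocompact groups the answer was known, because a compact strictly
pseudoconvex complex surface has connected boundary (see \cite{KR,EMM}).
Connectedness at infinity is also known when the bottom of the spectrum is large
enough (see \cite{LW}). The structure theorems for K\"ahler manifolds in
\cite{NR,DG} produce a fibration over a curve when there are at least three
ends. A closed three-manifold group would give exactly two ends, at least one of
them geometrically infinite, and these results do not exclude it.

Falbel \cite{F} looks at a configuration
from one of its ideal vertices, where it becomes a figure in the Euclidean
plane, defined up to similarity. Falbel adds the dilogarithms of the triangles
so obtained. He shows that this volume vanishes on closed CR manifolds, so it
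gives no obstruction here. Similar Euclidean figures appear in our
proof. Seen from a parabolic fixed point, they control the thin part of
the surface (section \ref{sec:vertex}). Together with a volume estimate (section
\ref{sec:volume}), this shows that a counterexample would have an end foliated
by complex curves (sections \ref{sec:harmonic} and \ref{sec:critical}). We then
look at each leaf from one of its own ideal points and prove that the triangles
seen there vary holomorphically with the leaf (section \ref{sec:leaves}). In the
limit this forces equality in the Schwarz lemma at every point of the ball, and
a configuration of four flags shows that to be impossible.

\section{Complex hyperbolic geometry (see \cite{Go})}

Let $\B\subset\C^2$ be the unit ball, with its invariant metric of holomorphic
sectional curvature $-4$. Plane domains carry their Poincar\'e metric of
curvature $-4$. By the Schwarz lemma, holomorphic maps between these spaces do
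not increase lengths.

Throughout, $\Gamma\subset PU(2,1)$ is discrete, torsion-free and finitely
presented, and $X=\B/\Gamma$ is noncompact unless stated otherwise. The letter
$C$ denotes constants which may change from line to line.

\subsection{The plane seen from an ideal vertex}\label{sec:vertex}

Sending a point $p\in\partial\B$ to infinity identifies $\B$ with the domain
$\rho=\Re w-|z|^2>0$, in which
$$
\cosh d\bigl((z,w),(z',w')\bigr)=\frac{|w+\bar w'-2z\bar z'|}{2\sqrt{\rho\rho'}}.
$$
The complex geodesics through $p$ are given by $z=\mathrm{const}$. Thus the
$z$-plane is the Euclidean plane attached to the vertex $p$ in \cite{F}. An
element which fixes $p$ and preserves the horospheres $\rho=\mathrm{const}$ has
the form
$$
(z,w)\mapsto(\lambda z+a,\ w+2\lambda\bar az+|a|^2+it),\qquad |\lambda|=1,
$$
and acts on that plane by an isometry. The elements with $\lambda=1$ form the
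Heisenberg group. A torsion-free discrete group $P$ of such elements (with any
$\lambda$) is called parabolic. It is virtually nilpotent (see \cite{Bo}).

\begin{dfn}
A cusp of $X$ is a conjugacy class of maximal parabolic subgroups of $\Gamma$
which act cocompactly on their horospheres.
\end{dfn}

So cusps always have finite volume in this paper. A cusp determines an end of
$X$ having the quotient of a horoball as a neighbourhood, and its group contains
a lattice of the Heisenberg group. The other parabolic subgroups are handled by
the following proposition.

\begin{prop}\label{prop:barrier}
Let $P$ be a parabolic group which is not cocompact on horospheres, and let
$o=(0,1)$. There is a positive $P$-invariant superharmonic function $G_P$ on
$\B$ such that $G_P(x)\to0$ as $d(x,Po)\to\infty$.
\end{prop}
\Pf Let $N(R)$ be the number of $\gamma\in P$ with $d(o,\gamma o)\leq R$. We
first show that
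\begin{equation}\label{eq:count}
N(R)\leq Ce^{3R/2}.
\end{equation}
For this we may pass to a subgroup of finite index and suppose $P$ nilpotent. A
nilpotent group of orientation preserving isometries of the plane either fixes a
point or consists of translations. If two of the translations were independent
over $\R$, the corresponding elements of $P$ would generate a lattice of the
Heisenberg group, which is excluded. In all cases, therefore, the orbit $Po$ is
seen from $p$ within bounded distance of a real line $l$.

On the horosphere $\rho=1$, with coordinates $(z,\Im w)$, Lebesgue measure is
$P$-invariant. Choose a small neighbourhood $O$ of $o$ in the horosphere whose
translates are disjoint. If $d(o,\gamma o)\leq R$, the distance formula shows
that $\gamma O$ lies in the set
$$
\mathrm{dist}(z,l)\leq C,\qquad |z|\leq Ce^{R/2},\qquad |\Im w|\leq Ce^{R}.
$$
Comparing measures gives (\ref{eq:count}).

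The Green function of $\B$ is a multiple of
$g(r)=\int_r^\infty(\sinh^3t\cosh t)^{-1}dt$, and $g(r)\leq Ce^{-4r}$ for
$r\geq1$. Put
$$
G_P(x)=\sum_{\gamma\in P}g\bigl(d(x,\gamma o)\bigr).
$$
Any ball of radius $R$ contains at most $N(2R)\leq Ce^{3R}$ points of $Po$.
Hence the series converges off $Po$, and $G_P(x)\leq Ce^{-d(x,Po)}$ when
$d(x,Po)\geq1$.
\EPf

\subsection{Configurations of four flags}

In \cite{F} each vertex comes with a complex line, the one tangent to the
sphere. The points below come with the line tangent to a level curve. The
polarization in the proof goes back to Calabi \cite{Ca}.

\begin{prop}\label{prop:flags}
There is no holomorphic map $F$ from $\B$ to the disc whose differential has
norm one at every point.
\end{prop}
\Pf We may suppose $F(0)=0$. In the coordinates $z=(z_1,z_2)$ of the ball, write
$F_j=\partial F/\partial z_j$ and $F_0=z_1F_1+z_2F_2$. Then
$$
\|dF\|^2=\frac{(1-|z|^2)\,(|F_1|^2+|F_2|^2-|F_0|^2)}{(1-|F|^2)^2}.
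$$
Parametrise the smooth curve $F=0$ near the origin by $z(t)$, and write $F_j(t)$
for $F_j(z(t))$. These three functions are the coefficients of the tangent line
at $z(t)$. The identity $\|dF\|=1$ says that
$$
F_1(t)\overline{F_1(s)}+F_2(t)\overline{F_2(s)}-F_0(t)\overline{F_0(s)}
=\frac1{1-\langle z(t),z(s)\rangle}
$$
for $s=t$. Both sides are holomorphic in $(t,\bar s)$, so it holds for all small
$s,t$.

Evaluate both sides on four distinct points of the curve. The $4\times4$ matrix
on the left has rank at most three. The right side is
$\sum_\alpha c_\alpha z(t)^\alpha\overline{z(s)^\alpha}$, summed over all
monomials, with every $c_\alpha>0$. Polynomials take arbitrary values at four
points, so the matrix on the right is positive definite. This is a
contradiction.
\EPf

\section{Volume and $L^2$-Betti numbers}\label{sec:volume}

In this section we show that a subset of $X$ of large volume has a large
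boundary. The use of $L^2$-Betti numbers for this purpose is due to Bowen
\cite{Bw}, who assumes a vanishing condition on the group. We only have
finiteness, and we argue in the manner of \cite{CG1}.

For $Y\subset X$, let $\beta_i(Y)$ be the $i$-th $L^2$-Betti number of the
preimage of $Y$ in $\B$, with its $\Gamma$-action. These are dimensions of
homology modules, and dimension is additive in exact sequences. For a compact
manifold their alternating sum is the Euler characteristic. For a closed
manifold they are computed by $L^2$ harmonic forms (see chapters 1 and 6 of
\cite{Lu}). The number $\beta_2(X)$ is finite, being at most the number of
relations in a presentation of $\Gamma$.

\begin{prop}\label{prop:collar}
There is a constant $C$ such that every compact set $Y\subset X$, with closed
$1$-neighbourhood $Y^+$, satisfies
$$
\vol(Y)\leq C\bigl(1+\vol(Y^+\setminus Y)\bigr).
$$
\end{prop}
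\Pf The chopping theorem of Cheeger and Gromov (Theorem 0.1 in \cite{CG2}) holds
in any complete manifold of bounded curvature. It gives a compact domain $U$
with smooth boundary such that $Y\subset U\subset Y^+$, the second fundamental
form of $\partial U$ is bounded by $C$, and
$\vol(\partial U)\leq C\vol(Y^+\setminus Y)$.

The Euler form of $\B$ is a positive multiple of the volume form. By the
Gauss--Bonnet--Chern formula with boundary,
$$
c\vol(U)\leq\chi(U)+C\vol(\partial U)
$$
with $c>0$. Every component of $U$ has a boundary, so $\beta_4(U)=0$ and
$\beta_0(U)\leq\beta_0(\partial U)$. The Mayer--Vietoris sequence of $U$ and its
complement gives $\beta_2(U)\leq\beta_2(X)+\beta_2(\partial U)$. Therefore
$$
\chi(U)\leq\beta_2(X)+\beta_0(\partial U)+\beta_2(\partial U).
$$

The preimage of $\partial U$ is a hypersurface of $\B$ with bounded second
fundamental form. Its curvature is thus bounded and its injectivity radius is
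bounded below, by universal constants. The Bochner formula and the mean value
inequality give $|\theta(x)|\leq C\|\theta\|_{2}$ for every $L^2$ harmonic form
$\theta$ on it. So the kernel of the projection onto harmonic forms is bounded
on the diagonal, and $\beta_i(\partial U)\leq C\vol(\partial U)$.
\EPf

\begin{prop}\label{prop:poincare}
Every compactly supported Lipschitz function $\varphi:X\to[0,1]$ satisfies
$$
\int_X\varphi^2\leq C\Bigl(1+\int_X|\nabla\varphi|^2\Bigr).
$$
\end{prop}
\Pf Lift $\varphi$ to $\B$ and average it with a smooth radial probability
kernel of radius $1$. This gives a function $\psi:X\to[0,1]$. Since the geodesic
flow preserves the Liouville measure,
$\|\psi-\varphi\|_2\leq\|\nabla\varphi\|_2$.

Let $\psi^+(x)$ be the maximum of $\psi$ on the closed unit ball about $x$, and
put $\delta=\psi^+-\psi$. By the Poincar\'e inequality in $\B$, $\delta(x)^2$ is
at most $C$ times the integral of $|\nabla\varphi|^2$ over the ball of radius
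$2$ about a lift of $x$. Integrating over $X$ gives
$\|\delta\|_2\leq C\|\nabla\varphi\|_2$.

Apply Proposition \ref{prop:collar} to $Y=\{\psi\geq t\}$, for which
$Y^+=\{\psi^+\geq t\}$, and integrate against $2t\,dt$ over $(0,1]$. We get
$$
\|\psi\|_2^2\leq C+C\int_X\bigl((\psi^+)^2-\psi^2\bigr)
\leq C\bigl(1+2\|\psi\|_2\|\delta\|_2+\|\delta\|_2^2\bigr).
$$
Hence $\|\psi\|_2^2\leq C(1+\|\delta\|_2^2)$, and the result follows.
\EPf

\section{Harmonic functions on ends}\label{sec:harmonic}

From now on we suppose that $X$ has finitely many cusps.

\begin{dfn}
A compact connected domain $K\subset X$ with smooth boundary is admissible if
all components of $X\setminus K$ are unbounded and each cusp has a horoball
neighbourhood among them. The remaining components are called free.
\end{dfn}

Every compact subset of $X$ lies in an admissible domain. We fix one, $K$.

\begin{prop}\label{prop:decay}
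On each free component $E$ there is a harmonic function $h$, with
$0\leq h\leq1$, which equals $1$ on $\partial E$ and tends to $0$ at infinity.
\end{prop}
\Pf Exhaust $X$ by smooth relatively compact domains $\Omega_j\supset K$. Let
$h_j$ be harmonic on $E\cap\Omega_j$, equal to $1$ on $\partial E$ and to $0$ on
$E\setminus\Omega_j$. These functions are subharmonic on $E$, their energies
decrease, and they increase to a harmonic function $h$. Extend them across
$\partial E$ by a fixed cut-off function. Proposition \ref{prop:poincare} then
shows that $h\in L^2(E)$.

Take the thick--thin decomposition of $X$, with a constant so small that $K$
lies in the interior of the thick part. By the Margulis lemma (see \cite{Bo}),
the components of the thin part form a locally finite family. Each one is either
relatively compact or of the form $T=\widetilde T/P$ with $P$ parabolic. Each
one is contained in $E$ or disjoint from it. If $T\subset E$, then $P$ is not
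cocompact on horospheres, because $E$ is free.

Fix $\eta>0$. Since $h\in L^2$, the mean value inequality shows that $h\leq\eta$
on the thick part of $E$ outside a compact set $K_\eta$. Let $T\subset E$ be a
thin component. If its boundary misses $K_\eta$, the maximum principle gives
$h_j\leq\eta$ on $T$ for all $j$, since $h_j$ has compact support. So
$h\leq\eta$ on $T$.

Finitely many thin components remain, and only the unbounded ones matter. For
such a component $T=\widetilde T/P$, the function $G_P$ of Proposition
\ref{prop:barrier} descends to $T$ and tends to $0$ at infinity. By local
finiteness, the points of $\widetilde T$ lying over a compact subset of $X$ stay
within bounded distance of $Po$. So $G_P$ has a positive lower bound near
$\partial T\cap K_\eta$. The maximum principle gives $h_j\leq\eta+CG_P$ on $T$,
with $C$ independent of $j$. We conclude that $\limsup h\leq\eta$ at infinity.
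\EPf

The next construction is standard on K\"ahler manifolds with several ends (cf.
\cite{LT,NR,DG}).

\begin{prop}\label{prop:pluri}
Let $E$ be a free component. Suppose that there is a second free component, or
that $\pi_1(E)\to\Gamma$ is not onto. Then there is a positive pluriharmonic
function $u$ on a neighbourhood of $\overline E$ which tends to $0$ at infinity
in $E$.
\end{prop}
\Pf Let $\Lambda$ be the image of $\pi_1(E)$ and put $X'=\B/\Lambda$. The set
$\overline E$ lifts isometrically to $X'$. Call $E'$ the lift of $E$. Under
either hypothesis, the preimage in $X'$ of the union of the free components has
a component $E''\neq E'$. Let $h'$ and $h''$ be the functions of Proposition
\ref{prop:decay}, pulled back to $E'$ and $E''$. Both have infimum $0$.

Since $\partial E'$ is compact, there is a smooth function
$\varphi:X'\to[0,1]$, equal to $0$ on $E'$ and to $1$ on $E''$, whose
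differential has compact support. Let $u_j$ be harmonic on the $j$-th domain of
an exhaustion of $X'$ and equal to $\varphi$ outside it. Then $0\leq u_j\leq1$,
and the energy of $u_j$ is at most that of $\varphi$. By the maximum principle,
$$
u_j\leq h'\ \mbox{ on }E',\qquad 1-u_j\leq h''\ \mbox{ on }E''.
$$
A subsequence converges to a harmonic function $u$ of finite energy which
satisfies the same inequalities. It is not constant, so it is positive.

The form $du$ is harmonic and in $L^2$. On a K\"ahler manifold the Laplacian
preserves types, so $\partial u$ is also harmonic and in $L^2$. On a complete
manifold such a form is closed (see \cite{Gr}). Thus $\bar\partial\partial u=0$.
\EPf

\section{Critical levels}\label{sec:critical}

In this section and the next, $E$ is a free component and $u$ is a function as
in the conclusion of Proposition \ref{prop:pluri}. Locally $u=\Re f$ with $f$
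holomorphic. The level curves of $f$ define a holomorphic foliation away from
the critical points of $u$. Homology has rational coefficients.

\begin{prop}\label{prop:finite}
There is $s>0$ such that $u$ has no critical point in $\{0<u<s\}$.
\end{prop}
\Pf As $\Gamma$ is finitely presented, $H_1(X)$ and $H_2(X)$ are carried by a
compact set $K_0\supset K$. We only consider values $a$ so small that
$E_a=\{x\in E: u(x)\leq a\}$ misses $K_0$. The levels $M_a=\{u=a\}$ are then
compact. The critical set is complex analytic and $u$ is locally constant on it.
So the critical values can accumulate only at $0$, and the critical set in one
level consists of finitely many points and compact curves.

\begin{enumerate}
\item {\sl If $a$ is a regular value, each component of $E_a$ has connected
boundary.}

By the maximum principle, every component of $X\setminus\mathrm{int}\,E_a$ meets
the connected set $X\setminus E$. So $X\setminus\mathrm{int}\,E_a$ is connected.
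If a component of $E_a$ had two boundary components, some loop would cross one
of them exactly once. This is impossible, because the loop is homologous to a
cycle in $K_0$.

\item {\sl Two compact leaves in the same component of a regular level are
homologous in that level.}

On the level, the foliation is defined by the nowhere vanishing closed form
$d\Im f$. The flow of a vector field on which this form equals $1$ permutes the
leaves and respects their orientations. The union of the images of any leaf is
open. So the flow is transitive on the leaves of each component.

\item {\sl Critical curves are multiple fibres.}

Let $Q$ be an irreducible critical curve in the level $c$. It is homologous to a
cycle in $K_0$, so $Q\cdot Q=0$. The form $\partial u$ vanishes along $Q$, so it
has no periods on a neighbourhood which retracts onto $Q$. There we have
$u-c=\Re f$, with $f$ vanishing on $Q$ to some order $m\geq2$.

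Write $\mathrm{div}f=mQ+Q'$. Then $Q'\cdot Q=\mathrm{div}f\cdot Q=0$, so $Q'$
misses $Q$. Hence $f$ maps a neighbourhood of $Q$ properly onto a small disc,
with $mQ$ as its only singular fibre.

Let $F$ be a nearby fibre, which may be disconnected. Let $\kappa$ be the degree
on $Q$ of the canonical bundle of $X$. It is positive, since the Ricci curvature
is negative. The adjunction formula gives $\chi(F)=-m\kappa$ and
$\chi(Q)\geq-\kappa$. Thus
\begin{equation}\label{eq:euler}
\chi(Q)-\chi(F)>0.
\end{equation}

\item {\sl Let $c$ be a critical value, $S=\{|u-c|\leq\epsilon\}$ and
$M=M_{c+\epsilon}$. For small $\epsilon$ we have $\chi(S,M)\geq1$, and the
boundary map $H_3(S,M)\to H_2(M)$ is zero.}

Around each critical curve $Q$ in the level $c$, take the box
$$
U=\{|\Re f|\leq\epsilon,\ |\Im f|\leq\epsilon\}.
$$
Let $S'$ be the closure of the complement of the boxes in $S$. The faces
$\Im f=\pm\epsilon$ are products over $[c-\epsilon,c+\epsilon]$. So the
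Mayer--Vietoris sequence gives
$$
H_*(S,M)=H_*(S',S'\cap M)\oplus\bigoplus_U H_*(U,U\cap M).
$$

The critical points in $S'$ are isolated and interior. Near such a point, add a
small generic linear function to $f$ and cut off. The point splits into
$\mu\geq1$ nondegenerate critical points, all of index two, where $\mu$ is its
Milnor number (see \cite{Mi}). So $H_*(S',S'\cap M)$ is concentrated in degree
two, where its dimension is $\sum\mu$.

A box $U$ retracts onto $Q$, and $U\cap M$ retracts onto $F=f^{-1}(\epsilon)$.
By (\ref{eq:euler}), the box contributes positively to $\chi(S,M)$. Moreover,
$H_3(U,U\cap M)$ is the kernel of $H_2(F)\to H_2(U)$. Since $U$ is connected,
steps 1 and 2 show that the components $F_i$ of $F$ are homologous in $M$. In
particular the K\"ahler form has the same positive integral on all of them. An
element $\sum n_i[F_i]$ of the kernel therefore has $\sum n_i=0$, and it
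vanishes in $H_2(M)$.
\end{enumerate}

Now fix a small regular value $b$, and put $W_a=\{a\leq u\leq b\}$ for regular
$a<b$. By step 4 and excision, $H_2(W_a)\to H_2(W_{a'})$ is injective for
$a'<a$. So $H_2(W_a)$ injects into $H_2(E_b)$, whose dimension is at most
$b_2(X)+b_2(M_b)$ by Mayer--Vietoris. By the maximum principle, every component
of $W_a$ meets $M_b$. Hence
$$
\chi(W_a)\leq b_0(M_b)+b_2(X)+b_2(M_b).
$$
On the other hand, step 4 shows that $\chi(W_a)$ is at least the number of
critical values in $[a,b]$. That number is therefore bounded as $a\to0$.
\EPf

\section{Leaves with cross-ratio structures}\label{sec:leaves}

Take $s<\min_{\partial E}u$ as in Proposition \ref{prop:finite}, and let $A$ be
a component of $\{0<u<s\}$. Then $u:A\to(0,s)$ is a proper submersion. On the
universal cover of $A$ we have $u=\Re\tau$ for a holomorphic function
$$
\tau:\widetilde A\to\Sigma=\{0<\Re\tau<s\}.
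$$
We write $L_\tau$ for its fibres. Their images in $A$ need not be closed.

Let $\xi_1,\xi_2$ be the real vector fields on $A$ which are orthogonal to the
leaves and satisfy $d\tau(\xi_1)=1$ and $d\tau(\xi_2)=i$. Fix
$\tau_0\in\Sigma$. Follow $\xi_1$ for time $\Re(\tau-\tau_0)$ and then $\xi_2$
for time $\Im(\tau-\tau_0)$, which is possible because $u$ is proper. This gives
maps $\Phi_\tau:L_{\tau_0}\to L_\tau$ and a diffeomorphism
$$
\Phi:\Sigma\times L_{\tau_0}\to\widetilde A.
$$

So each $L_\tau$ is connected and simply connected. Its induced metric is
complete, with curvature at most $-4$. The curvature is also bounded below,
since the levels of $u$ in $A$ are compact. By the Schwarz lemma of Ahlfors and
Yau, $L_\tau$ is conformally a disc, and its Poincar\'e metric is bi-Lipschitz
to the induced one. We identify $L_{\tau_0}$ with the upper half-plane $\HH$.

Let $\mu_\tau$ be the Beltrami coefficient of $\Phi_\tau$ on $\HH$, extended by
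zero to $\C$. As a tensor on $\HH$, it is pulled back from a compact level of
$u$, where it depends smoothly on $\tau$. So $\tau\mapsto\mu_\tau$ is a smooth
map into the open unit ball of $L^\infty(\C)$.

We recall the theorem of Ahlfors and Bers (see \cite{AB} and chapter V of
\cite{A}). For $\|\mu\|_\infty<1$ there is a unique quasiconformal homeomorphism
$w^\mu$ of the sphere with coefficient $\mu$ which fixes $0,1,\infty$. It
depends holomorphically on $\mu$, uniformly on compact subsets of $\C$. Its
derivative in a direction $\nu$ is $V\circ w^\mu$, where $V$ is continuous and
\begin{equation}\label{eq:V}
V(0)=V(1)=0,\qquad V(z)=O(|z|\log|z|)\ \mbox{ as }z\to\infty.
\end{equation}
The distribution $\bar\partial V$ is a bounded function, which vanishes almost
everywhere on $w^\mu(\{\nu=0\})$.

\begin{dfn}
Put $w_\tau=w^{\mu_\tau}$ and $D_\tau=w_\tau(\HH)$. The shape of a point
$x\in L_\tau$ is
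$$
Z(x)=w_\tau\bigl(\Phi_\tau^{-1}(x)\bigr)\in D_\tau.
$$
\end{dfn}

This is the simultaneous uniformization of Bers \cite{Be}, applied to each leaf.
The function $Z$ maps $L_\tau$ conformally onto $D_\tau$. It gives any four
points of the closed leaf a cross-ratio structure in the sense of \cite{F}, in
which the ideal vertex $\infty$ sees $0,1,x$ as the triangle $0,1,Z(x)$. The
trivialisation $\Phi$ is not holomorphic, but the triangles are.

\begin{prop}\label{prop:shape}
The function $Z$ is holomorphic on $\widetilde A$. For each
$\zeta\in\C\setminus\HH$, the function $\tau\mapsto w_\tau(\zeta)$ is
holomorphic on $\Sigma$.
\end{prop}
\Pf Use local holomorphic coordinates $(\tau,y)$ on $\widetilde A$. The function
$Z$ is holomorphic in $y$. Cauchy's formula, on the image under $\Phi_\tau$ of a
fixed small circle, shows that $Z$ is smooth in $(\tau,y)$.

Consider the complex vector field $\xi=\Phi_*(\partial/\partial\bar\tau)$, and
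let $\xi'$ and $\xi''$ be its parts of type $(1,0)$ and $(0,1)$. On each leaf
$\xi$ is bounded, again by compactness of the levels. We have $d\tau(\xi)=0$ and
$d\bar\tau(\xi)=1$. So $\xi'$ is tangent to the leaves, and
$\xi''Z=\partial Z/\partial\bar\tau$ in the coordinates $(\tau,y)$. In
particular $\xi''Z$ is holomorphic along each leaf.

Fix $\tau$, and identify $L_\tau$ with $D=D_\tau$ by means of $Z$. Write
$\partial w_\tau/\partial\bar\tau=V\circ w_\tau$. Then $V$ satisfies
(\ref{eq:V}), and $\bar\partial V$ is bounded and vanishes almost everywhere
outside $D$. Differentiating the identity $Z\circ\Phi_\tau=w_\tau$ gives
$$
V=\xi'Z+\xi''Z\qquad\mbox{on }D.
$$

Let $V_0$ be equal to $\xi'Z$ on $D$ and to $0$ elsewhere. The field $\xi'$ is
bounded in the Poincar\'e metric, so Koebe's theorem gives
\begin{equation}\label{eq:koebe}
|V_0(z)|\leq C\,\mathrm{dist}(z,\partial D)\leq C|z|.
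\end{equation}
On $D$ we have $\bar\partial V_0=\bar\partial V$. We claim that this holds on
all of $\C$, in the sense of distributions. Let $\varphi_\eta$ be a
$1/\eta$-Lipschitz function of $\mathrm{dist}(z,\partial D)$, equal to $0$ up to
distance $\eta$ and to $1$ beyond $2\eta$. Then
$$
\bar\partial(\varphi_\eta V_0)=\varphi_\eta\,\bar\partial V+V_0\,\bar\partial\varphi_\eta .
$$
By (\ref{eq:koebe}), the last term is uniformly bounded. It tends to $0$
pointwise as $\eta\to0$, and the claim follows by dominated convergence.

Thus $V-V_0$ is an entire function. By (\ref{eq:V}) and (\ref{eq:koebe}), it is
affine and vanishes at $0$ and $1$. So $V=V_0$. On $D$ this says that
$\partial Z/\partial\bar\tau=0$. Outside $D$ it says that
$\partial w_\tau(\zeta)/\partial\bar\tau=0$ for $\zeta\notin\HH$.
\EPf

A holomorphic motion of a subset of the sphere is a family of injections of that
subset into the sphere, parametrised by a disc. It is required to be holomorphic
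in the parameter and to be the inclusion at a base point. S\l odkowski's theorem
\cite{Sl} states that every holomorphic motion extends to a holomorphic motion
of the whole sphere, over the same disc.

\begin{prop}\label{prop:section}
Through every point of $\widetilde A$ there passes a holomorphic section
$\sigma:\Sigma\to\widetilde A$ of $\tau$.
\end{prop}
\Pf Since $\tau_0$ was arbitrary, we may suppose that the point is
$\zeta\in\HH=L_{\tau_0}$. By Proposition \ref{prop:shape}, $(\tau,Z)$ is a
holomorphic bijection from $\widetilde A$ onto $\{(\tau,z):z\in D_\tau\}$, hence
a biholomorphism. By the same proposition, $w_\tau$ is a holomorphic motion of
the complement of $\HH$, parametrised by the simply connected domain $\Sigma$.
Extend it to a holomorphic motion $\hat w_\tau$ of the sphere. By injectivity,
$\hat w_\tau(\zeta)\in D_\tau$ for all $\tau$. The required section is
$\tau\mapsto(\tau,\hat w_\tau(\zeta))$.
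\EPf

\section{Ends and three-manifold groups}

\begin{thm}\label{thm:ends}
Let $\Gamma\subset PU(2,1)$ be discrete, torsion-free and finitely presented,
and suppose that $X=\B/\Gamma$ has finitely many cusps. For every admissible
domain $K$, the complement $X\setminus K$ has at most one free component $E$,
and $\pi_1(E)\to\Gamma$ is onto. In particular, $X$ has at most one end which is
not a cusp.
\end{thm}
\Pf Suppose not. Proposition \ref{prop:pluri} gives a function $u$, and we use
the notation of section \ref{sec:leaves}. Choose $x_k\in A$ with $u(x_k)\to0$,
and holomorphic isometric coverings $\pi_k:\B\to X$ with $\pi_k(0)=x_k$.

The points $x_k$ leave every compact set, and $u$ tends to $0$ at infinity. So
there are balls $B_k\subset\B$ about $0$, with radii tending to infinity, such
that $\pi_k(B_k)\subset A$ and $\sup_{B_k}u\circ\pi_k\to0$. Lift $\pi_k$ to a
map $j_k:B_k\to\widetilde A$. Lift $\widetilde A\to X$ through $\pi_k$ to a map
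$r_k:\widetilde A\to\B$ such that $r_k\circ j_k$ is the identity. Define
$$
f_k=\frac{\tau\circ j_k-i\Im\tau(j_k(0))}{u(x_k)}.
$$
It maps $B_k$ holomorphically into the right half-plane, and $f_k(0)=1$.

Let $y\in B_k$, $\tau_0=\tau(j_k(y))$ and $a=\Re\tau_0$. By Proposition
\ref{prop:section} there is a section $\sigma$ through $j_k(y)$. The holomorphic
map $g=r_k\circ\sigma:\Sigma\to\B$ sends $\tau_0$ to $y$, and
$\tau\circ j_k\circ g$ is the identity near $\tau_0$. At $\tau_0$, the
Poincar\'e densities of the half-plane and of $\Sigma$ are
$$
\frac1{2a}\qquad\mbox{and}\qquad\frac{\pi}{2s\sin(\pi a/s)}.
$$
Since $g$ does not increase lengths, we obtain
$$
\|df_k(y)\|\geq\frac{\sin(\pi a/s)}{\pi a/s}.
$$
The right side tends to $1$ uniformly on $B_k$.

A subsequence of the $f_k$ converges to a holomorphic map $f$ from $\B$ to the
half-plane, with $\|df\|\geq1$ everywhere. By the Schwarz lemma, $\|df\|=1$
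everywhere. This contradicts Proposition \ref{prop:flags}.
\EPf

\subsection{Homological dimension}

\begin{thm}\label{thm:dim}
Let $\Gamma\subset PU(2,1)$ be discrete, torsion-free and finitely presented.
Suppose that it is not cocompact and contains no lattice of a Heisenberg
subgroup. Then $H_i(\Gamma;N)=0$ for all $i\geq3$ and all $\Gamma$-modules $N$.
\end{thm}
\Pf The manifold $X$ is aspherical, oriented and noncompact, so only $i=3$ needs
a proof. By Poincar\'e duality,
$$
H_3(\Gamma;N)=H^1_c(X;N)=\varinjlim H^1(X,X\setminus K;N),
$$
where the limit is taken over admissible domains. There are no cusps. So, by
Theorem \ref{thm:ends}, $X\setminus K$ is connected and its fundamental group
maps onto $\Gamma$. Restriction from $X$ to $X\setminus K$ is then bijective on
$H^0$ and injective on $H^1$. Hence $H^1(X,X\setminus K;N)=0$.
\EPf

\begin{thm}\label{thm:three}
Let $M$ be a closed aspherical three-manifold. If $\pi_1(M)$ is isomorphic to a
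discrete subgroup of $PU(2,1)$, then it contains a lattice of the Heisenberg
group with finite index. In particular, the fundamental group of a closed real
hyperbolic three-manifold has no discrete and faithful representation into
$PU(2,1)$.
\end{thm}
\Pf The group $\Gamma=\pi_1(M)$ is torsion-free and finitely presented. It has
$H_4(\Gamma;\Z/2)=0$, so it is not cocompact. It also has
$H_3(\Gamma;\Z/2)\neq0$. By Theorem \ref{thm:dim}, it contains a lattice $P$ of
the Heisenberg group. Since $H_3(P;\Z/2)\neq0$, the covering of $M$
corresponding to $P$ is compact, and so $P$ has finite index. The group of a
closed real hyperbolic manifold is not virtually nilpotent.
\EPf

{\bf Remarks}
\begin{enumerate}
\item Let $\Gamma\subset PU(2,1)$ be discrete and word hyperbolic, but not
cocompact. Theorem \ref{thm:dim} applies to a torsion-free subgroup of finite
index, whose homological and cohomological dimensions agree (see \cite{Bi}). So
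$\Gamma$ has virtual cohomological dimension at most two. By \cite{BM}, its
Gromov boundary has dimension at most one.

\item The number of ends of $X$ is at most $b_3(\Gamma)+1$. So the hypothesis on
cusps in Theorem \ref{thm:ends} holds whenever $\Gamma$ has a finite classifying
space.

\item Finite presentation cannot be replaced by finite generation. Some compact
complex hyperbolic surfaces fibre over a hyperbolic curve, with singular fibres
(see \cite{K1}). The preimage of an infinite cyclic subgroup of the orbifold
group of the base is finitely generated, and the corresponding covering has two
ends and no cusps.

\item The end of the proof is related to several known results. Compact ball
quotients admit no holomorphic submersion onto a curve (see \cite{K1,KM}). The
ball is neither the universal cover of a holomorphic family of Riemann surfaces
\cite{IN} nor the graph of a holomorphic motion of the disc \cite{GS}. Here the
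submersion is defined only on a covering of one end, and the leaves may be dense
in the levels. This is why we need Proposition \ref{prop:shape} and a passage to
the limit.
\end{enumerate}

\end{document}
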